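\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{conjecture*}{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\calm}{\mathcal{M}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\bohm}{\mathcal{B}}
\newcommand{\gtwo}{\ensuremath{\mathrm{G}_2}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Hess}{Hess}
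\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\setlist[enumerate]{label=(\roman*),leftmargin=*}

\title[Finiteness for nearly K\"ahler manifolds of large volume]{Finiteness theorems for nearly K\"ahler $6$--manifolds and \gtwo--holonomy cones of large volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nearly K\"ahler $6$--manifolds are the cross-sections of Riemannian cones with holonomy contained in \gtwo. Infinitely many are now known, but the infinite families that have been constructed all collapse. We prove finiteness theorems that assume only a lower bound on the volume, with no hypothesis on symmetry, curvature or topology.

Normalise the volume of the round sphere to be $1$. For every $v>\frac12$ the nearly K\"ahler $6$--manifolds of volume at least $v$ have finitely many diffeomorphism types. For $v>\frac{16}{27}$, the volume of the sine-cone over the cross-section of the conifold, their moduli space is compact and has finitely many components. In the latter range the complete \gtwo--manifolds with asymptotic volume ratio at least $v$ also have finitely many diffeomorphism types.
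\end{abstract}
\maketitle
\setcounter{secnumdepth}{1}

\section{Introduction}

Since the work of Bryant and Salamon \cite{BS}, cones have been the basic local models for singularities of metrics with holonomy \gtwo. A parallel \gtwo--structure on the cone over a Riemannian $6$--manifold $M$ can be written as $\varphi=r^2dr\wedge\omega+r^3\Real\Omega$, where $(\omega,\Omega)$ is an $\mathrm{SU}(3)$--structure on $M$ with
\begin{equation}\label{eq:NK}
d\omega=3\Real\Omega,\qquad d\Imag\Omega=-2\,\omega^2 .
\end{equation}

\begin{definition}
In this paper a \emph{nearly K\"ahler $6$--manifold} is a closed connected manifold $M^6$ with an $\mathrm{SU}(3)$--structure satisfying \eqref{eq:NK}. Its \emph{normalised volume} is $\vol(M)=\Vol(M)/\Vol(\Sph^6)$.
\end{definition}

Such a manifold is Einstein with $\Ric=5g$. Hence $0<\vol(M)\le1$, and $\vol(M)$ is the volume density of the \gtwo--cone at its vertex.

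There are four homogeneous simply connected examples \cite{Butruille}. Foscolo and Haskins \cite{FH} found the first two inhomogeneous ones, and drew attention to how few \gtwo--cones were known in comparison with cones of other special holonomies. Zhou \cite{Zhou} has recently constructed infinitely many nearly K\"ahler structures on $S^2\times S^4$, and has announced examples of infinitely many diffeomorphism types. All of these families collapse. So the question of scarcity now takes the following form: are there only finitely many nearly K\"ahler $6$--manifolds with volume bounded below?

For Calabi--Yau cones the corresponding boundedness statement is a theorem of Xu and Zhuang \cite{XZ}. Its proof belongs to birational geometry and has no counterpart for \gtwo. For general Einstein manifolds with lower volume and upper diameter bounds, the finiteness theorem of Cheeger and Naber \cite{CN} is restricted to dimension four. In higher dimensions that of Anderson and Cheeger \cite{AC} requires an $L^{n/2}$ bound on the curvature, and such a bound fails as soon as a non-flat cone like the conifold starts to form.

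We answer the question for large volume. Two nearly K\"ahler $6$--manifolds are called \emph{deformation equivalent} if, after a diffeomorphism, their structures are joined by a path of solutions to \eqref{eq:NK}. A \emph{\gtwo--manifold} is a connected $7$--manifold with a parallel \gtwo--structure.

\begin{theorem*}\hfill
\begin{enumerate}
\item For every $v>\frac12$, the nearly K\"ahler $6$--manifolds with $\vol(M)\ge v$ have finitely many diffeomorphism types.
\item For every $v>\frac{16}{27}$, the space of nearly K\"ahler $6$--manifolds with $\vol(M)\ge v$ is compact in the smooth topology, modulo diffeomorphisms. It contains finitely many deformation classes, and $\vol$ takes finitely many values on it.
\item For every $v>\frac{16}{27}$, the complete \gtwo--manifolds with asymptotic volume ratio at least $v$ have finitely many diffeomorphism types. Each is asymptotic to the cone over one of the manifolds in \textup{(ii)}.
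\item For every $v>\frac{16}{27}$, the closed connected nearly parallel \gtwo--manifolds with $\Ric=6g$ and volume at least $v\Vol(\Sph^7)$ have finitely many diffeomorphism types.
\end{enumerate}
\end{theorem*}

Thus for $v>\frac{16}{27}$ there are, up to deformation, finitely many \gtwo--cones of density at least $v$, and altogether they have finitely many topological types of desingularisation. No rate of convergence to the cone is asserted in (iii).

The two thresholds are volumes of singular nearly K\"ahler spaces. The first is that of $\Sph^6/\Z_2$, for $\Z_2\subset\gtwo$. The second is that of the sine-cone over the homogeneous Sasaki--Einstein $S^2\times S^3$, around which the construction in \cite{FH} is organised. By \cite[Table 2]{FH} the homogeneous structures on $\mathbb{CP}^3$ and $S^3\times S^3$ have volumes $\frac58$ and about $0.672$. The numerical values given there for the exotic $S^3\times S^3$ and $S^6$ are $0.5929$ and $0.5752$, on either side of $\frac{16}{27}\approx0.5926$.

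One would like to prove (i) for every $v>0$, and we have not been able to do so. In particular the flag manifold, of volume $\frac{15}{32}$, lies outside our range. For arbitrary $v$ we can show that only one kind of singularity could be responsible for a failure of finiteness.

\begin{theorem}\label{thm:allv}
Let $(M_i,g_i)$ be pairwise non-diffeomorphic nearly K\"ahler $6$--manifolds with $\inf_i\vol(M_i)>0$. Then, along a subsequence, there are $p_i\in M_i$ and $r_i\to0$ such that $(M_i,r_i^{-2}g_i,p_i)$ converges to $\R^2\times\R^4/\Gamma$, for a non-trivial finite group $\Gamma$ acting freely on $\Sph^3$.
\end{theorem}

The proofs draw on several earlier ideas. The restrictions that parallel forms place on the singularities of a limit space go back to Cheeger--Colding--Tian \cite{CCT} and Cheeger--Tian \cite{CT}. Spotti and Sun \cite{SS} used volume gaps for singularities to control limits of K\"ahler--Einstein manifolds, and the gap we need is due to Liu and Xu \cite{LiuXu}. The decomposition into bubbles and necks comes from \cite{AC,Bando}. Its extension to non-flat cones, using the discreteness of their densities, follows the strategy of Edelen \cite{Edelen} for minimal hypersurfaces. Our estimate on necks is a version of the effective uniqueness theorem of Colding and Minicozzi \cite{CM}. We give a direct proof of it in the form we need.

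\subsection*{Plan of the paper}

On small scales the torsion of a nearly K\"ahler structure is negligible, so every singularity that can form is modelled on a Calabi--Yau cone. In Section \ref{sec:limits} we deduce that above volume $\frac12$ all such cones have smooth cross-section, and that above $\frac{16}{27}$ they are all Euclidean.

When the cones have smooth cross-section, a degenerating manifold is built from pieces of bounded geometry, at many different scales, joined by long and almost conical necks. This alone does not control the diffeomorphism type. The cross-section of a neck could drift slowly around a loop in a moduli space of Einstein metrics, and so change the map by which two pieces are attached. In Section \ref{sec:necks} we rule this out. The tool is the B\"ohm functional \cite{Bohm}, which is used in \cite{FH} to prove that cohomogeneity one solutions converge to the sine-cone. It stays monotone without any symmetry if the principal orbits are replaced by hypersurfaces of constant mean curvature.

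In Section \ref{sec:finite} we assemble the pieces by an induction on the density, and obtain a finiteness theorem for Einstein manifolds of any dimension. Section \ref{sec:proof} contains the proofs of the Main Theorem and Theorem \ref{thm:allv}. In Section \ref{sec:conj} we discuss, without proofs, what we expect for small volume.

\section{Limit spaces and their cones}\label{sec:limits}

In this section we recall what we need about non-collapsed limits of Einstein manifolds and then specialise to the geometries of the Main Theorem. The main result is Proposition \ref{prop:cones}.

\subsection{Limits of Einstein manifolds}

Fix $n\ge4$ and put $m=n-1$. Write $\theta(p,r)$ for the volume of the ball $B(p,r)$ divided by that of the Euclidean ball of radius $r$. Let $\calm$ be a class of complete connected $n$--manifolds such that, for a fixed $c>0$,
\begin{equation}\label{eq:class}
\Ric=\Lambda g\ \text{ with }\ 0\le\Lambda\le m,\qquad \theta(p,1)\ge c\ \text{ for all }p .
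\end{equation}
A \emph{limit} of $\calm$ is a pointed Gromov--Hausdorff limit $(Y,y)$ of a sequence $(M_i,r_i^{-2}g_i,p_i)$ with $(M_i,g_i)\in\calm$ and $r_i\le1$. It is a \emph{blow-up} if $r_i\to0$. It is a \emph{blow-up cone} if in addition it is a metric cone with vertex $y$.

By the Bishop--Gromov inequality $\theta(y,r)$ is non-increasing in $r$. Its limit $\theta(y)\le 1$ as $r\to0$ is the \emph{density} at $y$. The density of a cone means the density at its vertex. We use the following standard results.

\begin{enumerate}[label=(F\arabic*)]
\item Every sequence as above has a convergent subsequence, and volumes of balls converge \cite{Colding,CC2}. By a diagonal argument, pointed limits of rescalings of blow-ups are blow-ups.
\item A blow-up on which $\theta(y,\cdot)$ is constant is a cone with vertex $y$ and connected cross-section. In particular, tangent cones of limits and tangent cones at infinity of blow-ups are blow-up cones. A tangent cone of $\R^k\times C(L)$ at a point outside $\R^k\times\{\text{vertex}\}$ splits off $\R^{k+1}$ \cite{CC1,CC2}.
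\item There is $\eta=\eta(n)>0$ such that every point of a limit $Y$ has density either $1$ or at most $1-\eta$. The points of density $1$ form an open set $Y_{\rm reg}$. This is a smooth Einstein manifold, and the convergence is smooth on its compact subsets \cite{Anderson,CC2}. The other points are called singular.
\item The singular set has Hausdorff dimension at most $n-4$ \cite{CN}.
\end{enumerate}

\begin{definition}
We say that $\calm$ \emph{has smooth cones} if no blow-up cone has a singular point other than its vertex.
\end{definition}

In this case every blow-up cone is the cone over a closed connected manifold $(L^m,\gamma)$ with $\Ric_\gamma=(m-1)\gamma$, which we call a \emph{link} of $\calm$.

\begin{lemma}\label{lem:isolated}
If $\calm$ has smooth cones, then the singular set of every limit is closed and discrete, and the set of links is compact in the smooth topology modulo diffeomorphisms.
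\end{lemma}

\begin{proof}
A singular point $x$ has $\theta(x,r)\le1-\eta$ for all $r$, and this inequality passes to limits. Suppose that singular points $x_k\ne x$ converged to $x$. Rescaling by $d(x,x_k)^{-1}$ would give a tangent cone with a singular point at distance $1$ from the vertex, which is excluded.

A sequence of blow-up cones subconverges to a blow-up cone. This is regular away from its vertex, so the links converge smoothly by (F3).
\end{proof}

\subsection{Cones with special holonomy}

The only algebro-geometric input in the paper is the following gap.

\begin{theorem}[Liu--Xu, Li--Xu]\label{thm:gap}
Let $L^5$ be a closed connected manifold whose cone carries a parallel $\mathrm{SU}(3)$--structure. If $L$ is not the unit sphere, then $\Vol(L)\le\frac{16}{27}\Vol(\Sph^5)$.
\end{theorem}

This combines three published statements. The cone together with its vertex is a normal affine threefold with a rational Gorenstein, hence klt, singularity \cite{vC}. Its normalised volume in the sense of algebraic geometry is computed by the Reeb valuation and equals $27\Vol(L)/\Vol(\Sph^5)$ \cite{LiXu}. That volume is $27$ at a smooth point, and at most $16$ at every other klt threefold point \cite{LiuXu}. If it is $27$, then $L$ is the unit sphere by the equality case of Bishop's inequality.

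\begin{prop}\label{prop:cones}
Let $\calm$ satisfy \eqref{eq:class}.
\begin{enumerate}
\item Suppose that $\calm$ consists of nearly K\"ahler $6$--manifolds. Then either $\calm$ has smooth cones, or $\R^2\times\R^4/\Gamma$ is a blow-up for some non-trivial $\Gamma$ acting freely on $\Sph^3$.
\item If moreover $\vol\ge v>\frac12$ on $\calm$, then $\calm$ has smooth cones. If $v>\frac{16}{27}$, then the only blow-up cone is $\R^6$.
\item The classes in parts \textup{(iii)} and \textup{(iv)} of the Main Theorem have smooth cones.
\end{enumerate}
\end{prop}

\begin{proof}
In each case the forms defining the structure have constant norm, and their covariant derivatives are bounded by a universal constant. After rescaling lengths by $r_i^{-1}$ the derivatives are $O(r_i)$. Hence the regular part of every blow-up carries a parallel $\mathrm{SU}(3)$--structure if $n=6$, and a parallel \gtwo--structure if $n=7$.

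Suppose that $\Ric=mg$ and $\Vol(M)\ge v\Vol(\Sph^n)$. Comparison with the sphere shows that every ball in $M$ has at least $v$ times the volume of the spherical ball of the same radius. So every blow-up cone has density at least $v$. The same holds for Ricci-flat manifolds with asymptotic volume ratio at least $v$. These comparisons also show that all the classes in the Main Theorem satisfy \eqref{eq:class}.

Assume now that $\calm$ does not have smooth cones. By (F2) some non-Euclidean blow-up cone splits off a line. Choose a non-Euclidean blow-up cone $\R^k\times C(L)$ with $k\ge1$ as large as possible. By (F2) and the maximality of $k$, its singular set is exactly $\R^k\times\{\text{vertex}\}$. So $L$ is a closed connected Einstein manifold other than the unit sphere, and $\dim L\ge3$ by (F4). There are three cases.

If $\dim L=3$, then $L$ has constant curvature. So $L=\Sph^3/\Gamma$ with $\Gamma$ non-trivial, and the density is $1/|\Gamma|\le\frac12$.

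If $\dim L=4$, then the smooth part of $C(L)$ has a parallel unit vector field $V$. For $n=6$ take $V=Je_1$, and for $n=7$ take the cross product $V=e_1\times e_2$, where the $e_j$ are the coordinate fields of $\R^k$. The function $f=\langle V,\partial_r\rangle$ on $L$ satisfies $f^2+|df|^2=1$ and $\Hess f=-f\gamma$. By Obata's theorem $L$ is the unit sphere, so this case does not occur.

If $\dim L=5$, then $n=7$ and $k=1$. The parallel \gtwo--structure and $e_1$ induce a parallel $\mathrm{SU}(3)$--structure on $C(L)$. The density is then at most $\frac{16}{27}$ by Theorem \ref{thm:gap}.

This proves (i), (iii) and the first statement in (ii). The second statement in (ii) follows by applying Theorem \ref{thm:gap} to the links of $\calm$.
\end{proof}

\section{The B\"ohm functional on a conical neck}\label{sec:necks}

Throughout this section and the next, $\calm$ satisfies \eqref{eq:class} and has smooth cones. We first show that blow-up cones have finitely many densities. We then foliate a neck by hypersurfaces of constant mean curvature. The main result, Proposition \ref{prop:drift}, is that the rescaled metrics on the leaves travel a bounded distance, however long the neck is.

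\subsection{The total scalar curvature}

For a metric $\gamma$ on a closed $m$--manifold let
\[
\cale(\gamma)=\Vol(\gamma)^{\frac2m-1}\int\Scal_\gamma .
\]
Write $\overline{\Scal}$ for the mean value of the scalar curvature, and a superscript $\circ$ for the trace-free part of a tensor. The $L^2$--gradient of $\cale$ is
\begin{equation}\label{eq:grad}
\nabla\cale(\gamma)=-\Vol(\gamma)^{\frac2m-1}\Big(\Ric^\circ-\tfrac{m-2}{2m}\big(\Scal-\overline{\Scal}\big)\gamma\Big).
\end{equation}
We need only a weak form of the \L ojasiewicz--Simon inequality \cite{Simon}, and we recall its proof.

\begin{lemma}\label{lem:LS}
Let $\gamma_0$ be an Einstein metric. There are $\nu\in(1,2]$ and $C$ such that
\[
|\cale(\gamma)-\cale(\gamma_0)|\le C\,\|\nabla\cale(\gamma)\|_{C^1(\gamma)}^{\nu}
\]
for all $\gamma$ in a neighbourhood of $\gamma_0$ in the smooth topology.
\end{lemma}

\begin{proof}
Both sides are invariant under diffeomorphisms. By the slice theorem \cite{Ebin} we may assume that $\gamma=\gamma_0+h$, with $h$ small and divergence-free with respect to $\gamma_0$. Let $X^k$ be the space of divergence-free symmetric $2$--tensors of class $C^{k,\alpha}$. The $L^2(\gamma_0)$--gradient of $h\mapsto\cale(\gamma_0+h)$ is an analytic map $G$ from a neighbourhood of $0$ in $X^2$ to $X^0$, and $\|G(h)\|\le C\|\nabla\cale(\gamma)\|_{C^1}$.

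The principal symbol of $dG_0$ at a covector $\xi$ acts on symmetric forms on $\xi^\perp$. It is a non-zero multiple of $h\mapsto h-(\operatorname{tr}h)\gamma_0|_{\xi^\perp}$, which is invertible because $m\ge3$. Thus $dG_0$ is a symmetric Fredholm operator of index zero. Let $\Pi$ be the $L^2$--projection onto its kernel $E$. Then $G+\Pi$ has an analytic local inverse $\Psi$, and $F(e)=\cale(\gamma_0+\Psi(e))$ is analytic near $0\in E$.

Since $h=\Psi(G(h)+\Pi h)$, we have $\|h-\Psi(\Pi h)\|\le C\|G(h)\|$. Hence $\|G\|\le C\|G(h)\|$ along the segment from $h$ to $\Psi(\Pi h)$. It follows that
\[
|\cale(\gamma)-F(\Pi h)|\le C\|G(h)\|^2,\qquad |\nabla F(\Pi h)|\le C\|G(h)\| .
\]
The finite-dimensional \L ojasiewicz inequality $|F-F(0)|\le C|\nabla F|^\nu$ completes the proof.
\end{proof}

\begin{corollary}\label{cor:Theta}
The set $\Theta$ of densities of blow-up cones is finite.
\end{corollary}

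\begin{proof}
A link is a critical point of $\cale$, with $\cale=m(m-1)\Vol^{2/m}$. By Lemma \ref{lem:LS} the volume is locally constant on the set of links. This set is compact by Lemma \ref{lem:isolated}.
\end{proof}

Note that $1\in\Theta$. From now on we fix $\delta>0$ smaller than the distance between any two distinct elements of $\Theta$.

\subsection{Foliating a neck}

We write $a_i\ll b_i$ if $a_i/b_i\to0$.

\begin{definition}\label{def:neck}
A \emph{neck} of density $\theta_0<1$ consists of $(M_i,g_i)\in\calm$, points $q_i\in M_i$ and radii $s_i\ll t_i\le1$ with the following property: along any subsequence, $\theta(q_i,r_i)\to\theta_0$ whenever $s_i\ll r_i\ll t_i$. If $\calm$ is a scale-invariant class of Ricci-flat manifolds, we also allow $t_i=\infty$.
\end{definition}

Fix a neck, and let $\call$ be the compact set of links whose cones have density $\theta_0$. By (F1) and (F2), every limit based at $q_i$ and taken at scales $s_i\ll r_i\ll t_i$ is the cone over an element of $\call$. Arguing by contradiction and using (F3), we obtain the following.
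\begin{equation}\label{eq:close}
\parbox{0.84\textwidth}{Given $k$ and $\epsilon>0$, if $K$ and then $i$ are large, then for every $\rho\in[Ks_i,t_i/K]$ the annulus $\{\rho/4<d(q_i,\cdot)<4\rho\}$ with the metric $\rho^{-2}g_i$ is $\epsilon$--close in $C^k$ to the corresponding annulus in the cone over some element of $\call$.}
\end{equation}
Here it is understood that $d(q_i,\cdot)/\rho$ is uniformly $\epsilon$--close to the radial coordinate of the cone.

\begin{lemma}\label{lem:CMC}
For $K$ and then $i$ large, there is a smooth family of closed hypersurfaces $\Sigma_i(\rho)\subset M_i$, for $\rho\in[Ks_i,t_i/K]$, with the following properties.
\begin{enumerate}
\item $\Sigma_i(\rho)$ has constant mean curvature $m/\rho$. It bounds a compact domain $D_i(\rho)$ with $B(q_i,\rho/2)\subset D_i(\rho)\subset B(q_i,2\rho)$.
\item The hypersurfaces foliate the region between any two of them.
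\item At the scale $\rho$ the foliation has bounded geometry of every order, uniformly in $i$ and $\rho$. By increasing $K$ it can be made as close as we wish, in any given $C^k$, to the foliation of a cone over an element of $\call$ by its cross-sections.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta=\operatorname{div}\operatorname{grad}$. On the cone over $L\in\call$, the linearisation of the mean curvature at the cross-section $r=1$ is $-(\Delta+m)$. Since $\theta_0<1$, the link is not the unit sphere. By the Lichnerowicz--Obata theorem the non-zero eigenvalues of $-\Delta$ then exceed $m$. So $\Delta+m$ is invertible, uniformly on the compact set $\call$.

By \eqref{eq:close} and the implicit function theorem, there is for each $\rho$ a unique hypersurface of mean curvature $m/\rho$ that is $C^{2,\alpha}$--close, at the scale $\rho$, to the cross-section. Two identifications as in \eqref{eq:close} differ by an approximate isometry that almost preserves the radial coordinate. By uniqueness, the hypersurface does not depend on the identification.

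The implicit function theorem also shows that the hypersurfaces depend smoothly on $\rho$, with normal speed close to $1$. This gives (i), (ii) and the closeness in (iii). The bounds of every order follow from elliptic regularity for the Einstein and mean curvature equations.
\end{proof}

Foliations of this kind were used for necks of Einstein $4$--manifolds by Ozuch \cite{Ozuch}.

\subsection{The evolution equations}

We drop the index $i$ and put $\tau=\log\rho$. Identify the leaves with one another by the normal flow. The metric and the Weingarten operator of the leaves can then be written as
\[
g=\rho^2\big(N^2d\tau^2+\gamma_\tau\big),\qquad S=\rho^{-1}(\mathrm{id}+A),\qquad\operatorname{tr}A=0 .
\]
Here $N$ is close to $1$ and $A$ is small. Put $\lambda=\Lambda\rho^2$, so that $0\le\lambda\le m/K^2$. A prime denotes $\partial_\tau$, and all operators and norms refer to $\gamma_\tau$.

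\begin{lemma}
The following equations hold.
\begin{align}
\gamma'&=2(N-1)\gamma+2N\gamma(A\,\cdot,\cdot),\label{eq:gamma}\\
m&=\Delta N+(m+\lambda+|A|^2)N,\label{eq:lapse}\\
N\Ric^\circ_\gamma&=A'+(mN-1)A+\Hess^\circ N,\label{eq:ric}\\
\Scal_\gamma+|A|^2&=(m-1)(m+\lambda).\label{eq:gauss}
\end{align}
\end{lemma}

\begin{proof}
Consider hypersurfaces of an Einstein manifold moving with normal speed $u$. Let $h$ be the induced metric and $l=\operatorname{tr}S$. The variation formulae and the Gauss equation give
\begin{gather*}
h'=2u\,h(S\,\cdot,\cdot),\qquad l'=-\Delta_hu-(|S|^2+\Lambda)u,\\
S'=-\Hess_hu+u(\Ric_h-lS-\Lambda\,\mathrm{id}),\qquad \Scal_h=(m-1)\Lambda+l^2-|S|^2 .
\end{gather*}
Substitute $u=\rho N$, $h=\rho^2\gamma$ and $l=m/\rho$, and take the trace-free part of the third equation.
\end{proof}

Let $V=\Vol(\gamma_\tau)$. By \eqref{eq:gauss}, B\"ohm's expression
\[
\bohm=V^{2/m}\big(\Scal_\gamma+|A|^2\big)=(m-1)(m+\lambda)V^{2/m}
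\]
is constant on each leaf, just as in the cohomogeneity one case \cite[\S6]{FH}. It is a Riemannian analogue of the reduced Hamiltonian of Fischer and Moncrief \cite{FM}.

\begin{lemma}\label{lem:bohm}
We have
\[
\bohm=\cale(\gamma_\tau)+V^{\frac2m-1}\int|A|^2,\qquad
\bohm'=-2(m-1)V^{\frac2m-1}\int N|A|^2 .
\]
\end{lemma}

\begin{proof}
The first formula is obtained by averaging the definition over the leaf. By \eqref{eq:gamma} we have $V'=m\int(N-1)$, and also $\lambda'=2\lambda$. Hence
\[
\bohm'=2(m-1)V^{\frac2m-1}\int\big((m+\lambda)N-m\big).
\]
Integrating \eqref{eq:lapse} shows that the last integral equals $-\int N|A|^2$.
\end{proof}

\subsection{The leaves do not drift}

\begin{prop}\label{prop:drift}
Fix $K$ sufficiently large. For every $k$ there is a constant $C_k$ such that, for all large $i$,
\[
\int_{\log(Ks_i)}^{\log(t_i/K)}\|\gamma'\|_{C^k(\gamma_\tau)}\,d\tau\le C_k .
\]
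\end{prop}

\begin{proof}
Divide the range of $\tau$ into intervals $[\tau_j,\tau_{j+1}]$ of length between $1$ and $2$. Let $W_j$ be the corresponding part of the neck, with the metric $N^2d\tau^2+\gamma_\tau$. Let $\cale_0$ be the common value of $\cale$ on $\call$, and put
\[
b_j=\bohm(\tau_j)-\cale_0,\qquad d_j=b_j-b_{j+1} .
\]
For $K$ large we have $|b_j|\le1$. By Lemma \ref{lem:bohm}, $d_j$ is non-negative and comparable to $\|A\|^2_{L^2(W_j)}$. All constants below are independent of $i$ and $j$.

The regions $W_j$ have bounded geometry, and all derivatives of $A$ are bounded on them. Interpolating between $L^2$ and $C^{k'}$ with $k'$ large therefore gives
\begin{equation}\label{eq:interp}
\|A\|_{C^k(W_j)}\le C_{k,q}\,d_j^{\,q}\qquad\text{for all $k$ and all }0<q<\tfrac12 .
\end{equation}
Next write \eqref{eq:lapse} as $(\Delta+m+\lambda)\big(N-\frac m{m+\lambda}\big)=-|A|^2N$. For $K$ large the operator on the left is uniformly invertible, so on each leaf
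\begin{equation}\label{eq:N}
\big\|N-\tfrac m{m+\lambda}\big\|_{C^k}\le C_k\|A\|_{C^k}.
\end{equation}
Now \eqref{eq:grad}, \eqref{eq:ric}, \eqref{eq:gauss} and \eqref{eq:N} give $\|\nabla\cale(\gamma_\tau)\|_{C^1}\le C\|A\|_{C^3(W_j)}$ for $\tau\in[\tau_j,\tau_{j+1}]$.

Since $\call$ is compact, Lemma \ref{lem:LS} holds with a single $\nu$ and $C$ on a neighbourhood of $\call$. For $K$ large this neighbourhood contains every $\gamma_\tau$, up to diffeomorphism. Together with the first formula of Lemma \ref{lem:bohm}, this yields $|b_j|,|b_{j+1}|\le C\|A\|^\nu_{C^3(W_j)}$. Because $\nu>1$, estimate \eqref{eq:interp} then gives some $\kappa\in(\frac12,1)$ with
\begin{equation}\label{eq:discrete}
\max(|b_j|,|b_{j+1}|)\le C\,d_j^{\,\kappa}.
\end{equation}

Fix $q$ with $1-\kappa<q<\frac12$. For an integer $a\ge0$, let $J_a$ be the set of $j$ for which $\max(|b_j|,|b_{j+1}|)$ lies in $(2^{-a-1},2^{-a}]$. An index that lies in no $J_a$ has $d_j=0$. Since $b_j$ is monotone, $\sum_{j\in J_a}d_j\le2^{1-a}$. By \eqref{eq:discrete}, $d_j\ge C^{-1}2^{-a/\kappa}$ for $j\in J_a$. Therefore
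\[
\sum_jd_j^{\,q}=\sum_{a\ge0}\sum_{j\in J_a}d_j\cdot d_j^{\,q-1}\le C\sum_{a\ge0}2^{-a\left(1-\frac{1-q}{\kappa}\right)}\le C .
\]
Finally, by \eqref{eq:gamma}, \eqref{eq:interp} and \eqref{eq:N} we have $\|\gamma'\|_{C^k}\le C_k(d_j^{\,q}+\lambda)$ on $W_j$. Since $\int\lambda\,d\tau\le m/(2K^2)$, the proposition follows.
\end{proof}

\begin{corollary}\label{cor:attach}
Suppose that $t_i\le1$, and fix $K$ as in Proposition \ref{prop:drift}. Let $f_i^-\colon\Sigma^-\to\Sigma_i(Ks_i)$ and $f_i^+\colon\Sigma^+\to\Sigma_i(t_i/K)$ be diffeomorphisms from fixed manifolds, such that $s_i^{-2}(f_i^-)^*g_i$ and $t_i^{-2}(f_i^+)^*g_i$ converge smoothly to Riemannian metrics. Let $\phi_i\colon\Sigma^-\to\Sigma^+$ be the diffeomorphism induced by the normal flow across the neck. Then, along a subsequence, all the $\phi_i$ are isotopic.
\end{corollary}

\begin{proof}
The case $k=0$ of Proposition \ref{prop:drift} shows that all the metrics $\gamma_\tau$ are uniformly equivalent to the initial one. The $\tau$--derivative of the Levi-Civita connection is linear in $\nabla\gamma'$. By induction on $k$ and Gronwall's inequality, the derivatives of $\gamma_\tau$ of every order, taken with respect to the initial metric, are also uniformly bounded.

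Thus $\phi_i$ pulls back a convergent sequence of metrics on $\Sigma^+$ to a precompact sequence of metrics on $\Sigma^-$. Isometries between smoothly convergent metrics on closed manifolds subconverge smoothly. So a subsequence of $\phi_i$ converges to a diffeomorphism, and its terms are eventually isotopic to the limit.
\end{proof}

\section{Finiteness of diffeomorphism types}\label{sec:finite}

We now prove the general finiteness theorem behind parts (i), (iii) and (iv) of the Main Theorem. Near each singular point of a limit we find a single neck, inside which all densities are strictly larger. Corollary \ref{cor:Theta} ensures that this process ends.

\begin{theorem}\label{thm:finite}
Let $\calm$ satisfy \eqref{eq:class} and have smooth cones.
\begin{enumerate}
\item For every $D$, the closed manifolds in $\calm$ of diameter at most $D$ have finitely many diffeomorphism types.
\item If $\calm$ is a scale-invariant class of Ricci-flat manifolds, then its members have finitely many diffeomorphism types. Each is asymptotic to the cone over a link of $\calm$.
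\end{enumerate}
\end{theorem}

\begin{lemma}[Bubbling Lemma]\label{lem:bubble}
Suppose that $(M_i,t_i^{-2}g_i,x_i)\to(Y,x)$ with $t_i\le1$, and that $x$ is singular with density $\theta_0$. Along a subsequence there is a neck $(M_i,q_i,s_i,t_i)$ of density $\theta_0$ with $q_i\to x$, such that $(M_i,s_i^{-2}g_i,q_i)$ converges to a space $(Z,z)$ in which every point has density at least $\theta_0+\delta$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:isolated} we can choose $\epsilon>0$ so that $x$ is the only singular point in $B(x,2\epsilon)$. For $q\in B(x_i,\epsilon t_i)$ put
\[
s(q)=\sup\{r\le t_i:\theta(q,r)\ge\theta_0+\delta\}.
\]
Since $\theta_0+\delta<1$ and $M_i$ is smooth and complete, $s$ has positive infimum on this ball. Choose $q_i$ so that $s_i=s(q_i)$ is at most twice the infimum.

We have $\theta(x,r)\le\theta_0$ for every $r$. Volume convergence then gives $s(x_i)\ll t_i$, and hence $s_i\ll t_i$. Along any sequence of points converging to a regular point of $Y$, the ratio $s/t_i$ is bounded below. So $q_i\to x$.

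Pass to a subsequence along which $(M_i,s_i^{-2}g_i,q_i)$ converges to some $(Z,z)$. By the choice of $q_i$,
\[
\theta(z,1)=\theta_0+\delta,\qquad \theta(z',\tfrac12)\ge\theta_0+\delta\quad\text{for all }z'\in Z .
\]
The second inequality is the required bound on the densities of $Z$.

Now let $s_i\ll r_i\ll t_i$. For fixed $R,r>0$ and large $i$, monotonicity gives
\[
\theta(q_i,rt_i)\le\theta(q_i,r_i)\le\theta(q_i,Rs_i).
\]
Let $i\to\infty$, and then $r\to0$ and $R\to\infty$. We find that all limit points of $\theta(q_i,r_i)$ lie between $\theta_0$ and $\theta_\infty=\lim_{R\to\infty}\theta(z,R)$. In particular $\theta_0\le\theta_\infty\le\theta_0+\delta$. But $\theta_\infty$ is the density of a tangent cone at infinity of $Z$, so it belongs to $\Theta$. By the choice of $\delta$ we have $\theta_\infty=\theta_0$, and so we have a neck.
\end{proof}

For the induction we need a version of Theorem \ref{thm:finite}(i) that keeps track of a boundary. Suppose that $(M_i,t_i^{-2}g_i,p_i)\to(Y,y)$. Let $\Phi_i$ be the embeddings into $M_i$, defined on an exhaustion of $Y_{\rm reg}$, that realise the smooth convergence. Let $\Sigma\subset Y_{\rm reg}$ be a closed hypersurface, possibly empty. We say that embeddings $f_i\colon\Sigma\to M_i$ \emph{converge} if $\Phi_i^{-1}\circ f_i$ converges smoothly to the inclusion.

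\begin{prop}\label{prop:relative}
Suppose that $(M_i,t_i^{-2}g_i,p_i)\to(Y,y)$ with $t_i\le1$. Let $U_i\subset B(p_i,Rt_i)$ be compact domains with smooth boundary, where $R$ is fixed. Let $f_i\colon\Sigma\to\partial U_i$ be diffeomorphisms that converge. Then, along a subsequence, there are a compact manifold $U$ with $\partial U=\Sigma$ and diffeomorphisms $U\to U_i$ extending $f_i$.
\end{prop}

\begin{proof}
The densities of the points of $Y$ lie in the finite set $\Theta$. We use downward induction on the smallest of them.

By Lemma \ref{lem:isolated} the closed ball of radius $R$ in $Y$ contains finitely many singular points, and none lies on $\Sigma$. Pass to a subsequence so that, for each of them, a ball of fixed rescaled radius around the approximating points is either always contained in $U_i$ or always disjoint from it. Let $P$ be the set of singular points of the first kind. In the initial case of the induction $Y$ is smooth and $P$ is empty.

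For each $x\in P$ apply the Bubbling Lemma. We obtain a neck with inner scale $s_i^x$ and inner limit $Z^x$. Fix $K$ so large that the results of Section \ref{sec:necks} apply to all these necks, and so that the domains $D^x_i(t_i/K)$ are disjoint and lie in the interior of $U_i$. This divides $U_i$ into three kinds of pieces:
\begin{itemize}[leftmargin=*]
\item the outer piece $O_i$, which is the closure of $U_i\setminus\bigcup_xD^x_i(t_i/K)$;
\item the foliated necks;
\item the inner pieces $D^x_i(Ks_i^x)$.
\end{itemize}
The two end leaves of each neck have neighbourhoods of bounded geometry at their own scales. So, along a subsequence, they admit convergent parametrisations $f_i^{x,+}$ and $f_i^{x,-}$ by closed hypersurfaces $\Sigma^{x,+}\subset Y_{\rm reg}$ and $\Sigma^{x,-}\subset Z^x_{\rm reg}$.

The outer pieces stay a definite rescaled distance away from the singular points. Hence the domains $\Phi_i^{-1}(O_i)$ lie in a fixed compact subset of $Y_{\rm reg}$. Their boundaries converge smoothly to $\Sigma\cup\bigcup_x\Sigma^{x,+}$, and a small ambient isotopy makes the parametrised boundary equal to this hypersurface. Only finitely many compact domains have that boundary. So, along a subsequence, there are a fixed manifold $O$ and diffeomorphisms $O\to O_i$ extending $f_i$ and all the $f_i^{x,+}$. If $P$ is empty this completes the proof.

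The smallest density in $Z^x$ is strictly larger than the smallest density in $Y$. By induction, along a subsequence there are a fixed manifold $D^x$ and diffeomorphisms $D^x\to D^x_i(Ks_i^x)$ extending $f_i^{x,-}$.

The normal flow identifies each neck with a product. Therefore $U_i$ is diffeomorphic, compatibly with $f_i$, to the manifold obtained by attaching each $D^x$ to $O$ along the map $\phi_i^x\colon\Sigma^{x,-}\to\Sigma^{x,+}$ given by the flow. By Corollary \ref{cor:attach} the isotopy classes of these maps are constant along a further subsequence. Hence so is the diffeomorphism type of $U_i$ relative to its boundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
It suffices to show that every sequence $M_i$ has a subsequence of mutually diffeomorphic manifolds. In case (i) this is Proposition \ref{prop:relative} with $t_i=1$, $U_i=M_i$ and $\Sigma$ empty.

In case (ii), scale invariance implies that every pointed limit of rescaled members of $\calm$ is a blow-up. In particular the asymptotic volume ratio of each $M_i$ belongs to $\Theta$, and we may assume that it is a constant $\theta_0$. If $\theta_0=1$, then $M_i=\R^n$.

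Otherwise choose any $q_i\in M_i$, and rescale so that $\theta(q_i,1)=\theta_0+\delta$. A subsequence of $(M_i,g_i,q_i)$ converges to some $(Y,y)$. The asymptotic volume ratio of $Y$ lies in $\Theta\cap[\theta_0,\theta_0+\delta]=\{\theta_0\}$. If $r_i\to\infty$, then $\theta_0\le\theta(q_i,r_i)\le\theta(q_i,R)$ for any fixed $R$ and large $i$. Hence $\theta(q_i,r_i)\to\theta_0$, and we have a neck with $s_i=1$ and $t_i=\infty$.

By Lemma \ref{lem:CMC}, $M_i$ is the union of $D_i(K)$ and an open collar. The boundaries of the $D_i(K)$ subconverge in $Y_{\rm reg}$. By Proposition \ref{prop:relative} these domains are mutually diffeomorphic along a subsequence, and therefore so are the $M_i$.

Finally, apply Proposition \ref{prop:drift} to a constant sequence. It shows that $\gamma_\tau$ converges smoothly as $\tau\to\infty$. By Lemma \ref{lem:CMC}(iii) the limit is a link and $N\to1$. So $g=N^2d\rho^2+\rho^2\gamma_{\log\rho}$ is asymptotic to the cone over that link.
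\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

The statements about diffeomorphism types now follow at once. For part (ii) we need in addition the local analytic structure of the moduli space.

\subsection{Diffeomorphism types}

By Myers' theorem the closed manifolds in the Main Theorem have diameter at most $\pi$. Parts (i) and (iv) therefore follow from Proposition \ref{prop:cones} and Theorem \ref{thm:finite}(i).

Part (iii) follows from Proposition \ref{prop:cones}(iii) and Theorem \ref{thm:finite}(ii). The asymptotic cone carries a parallel \gtwo--structure, so its link is nearly K\"ahler. The normalised volume of the link is the asymptotic volume ratio, which is at least $v$.

\begin{proof}[Proof of Theorem \ref{thm:allv}]
The class $\calm=\{M_i\}$ satisfies \eqref{eq:class}. By Theorem \ref{thm:finite}(i) it does not have smooth cones. By Proposition \ref{prop:cones}(i) some $\R^2\times\R^4/\Gamma$ with $\Gamma$ non-trivial is a blow-up. Every blow-up of a single closed manifold is Euclidean, so this one arises along a subsequence of the $M_i$.
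\end{proof}

\subsection{Compactness and deformation classes}

\begin{proof}[Proof of part \textup{(ii)} of the Main Theorem]
Let $M_i$ be nearly K\"ahler with $\vol(M_i)\ge v>\frac{16}{27}$. Pass to a subsequence with a Gromov--Hausdorff limit. By Proposition \ref{prop:cones}(ii) all tangent cones of the limit are Euclidean. By (F3) the limit is a closed Einstein manifold $(M,g)$, and after applying diffeomorphisms $g_i\to g$ smoothly on $M$.

A nearly K\"ahler structure inducing $g_i$ is the same as a parallel \gtwo--structure $\varphi_i$ inducing the cone metric $dr^2+r^2g_i$. The $\varphi_i$ are parallel and have constant norm, so a subsequence converges smoothly to a parallel \gtwo--structure $\varphi$ on the cone over $(M,g)$. This proves compactness.

By Lemma \ref{lem:LS} we have $\Vol(g_i)=\Vol(g)$ for large $i$. Together with compactness, this shows that only finitely many volumes occur.

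To obtain finitely many deformation classes, it remains to show that $\varphi_i$ and $\varphi$ define deformation equivalent structures for large $i$. We use Koiso's theorem \cite{Koiso}, see also \cite[Chapter 12]{Besse}. It states that the Einstein metrics near $g$ that have the same volume and lie in the Ebin slice through $g$ form a real analytic subset of a finite-dimensional real analytic manifold $\mathcal Z$ of metrics. After applying diffeomorphisms converging to the identity, we may assume that $g_i\in\mathcal Z$.

Fix a point $o$ of $\R^+\times M$. Let $\mathcal N$ be the set of pairs $(h,\chi)$ such that
\begin{itemize}[leftmargin=*]
\item $h\in\mathcal Z$;
\item $\chi$ is a definite $3$--form at $o$ inducing the metric $dr^2+r^2h$ there;
\item $\chi$ is fixed by the parallel transport of $dr^2+r^2h$ around every loop based at $o$.
\end{itemize}
By the holonomy principle, $\mathcal N$ parametrises the nearly K\"ahler structures whose metric lies in $\mathcal Z$. Parallel transport around a given loop depends analytically on $h$. So $\mathcal N$ is the common zero set of a family of real analytic functions on a finite-dimensional manifold. It is therefore a real analytic set, and in particular locally path connected. Since $(g_i,\varphi_i(o))\to(g,\varphi(o))$ in $\mathcal N$, these points are joined by a path for large $i$.
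\end{proof}

\section{Conjectures}\label{sec:conj}

Nothing in this final section is proved or used above. We expect that the threshold in part (i) of the Main Theorem comes only from the method.

\begin{conjecture*}
For every $v>0$, the nearly K\"ahler $6$--manifolds with $\vol(M)\ge v$ have finitely many diffeomorphism types.
\end{conjecture*}

By Theorem \ref{thm:allv} one has to understand curves of singularities $\C^2/\Gamma$. Such a curve can be smoothed in many topologically different ways, as the hypersurfaces $x^2+y^2+z^2=\epsilon P(w)$ show when $P$ has many zeroes. So a global argument along the curve seems to be needed.

Here is a heuristic for $\Gamma=\Z_2$. Let $f$ be the period of $\omega$ on the vanishing $2$--spheres. It is a function, defined up to sign, on the singular curve $\Sigma$. Integrating \eqref{eq:NK} over these spheres suggests that $\Delta f+12f=0$, and that $f$ behaves like $\Real w^{3/2}$ at the branch points of its double cover. An Euler characteristic count on that cover then shows that there are generically $2\chi(\{f>0\})-2\chi(\Sigma)$ branch points. The Faber--Krahn inequality should bound the number of components of $\{f>0\}$ in terms of the area of $\Sigma$. We have not been able to make this rigorous.

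We also do not know whether compactness really fails at $\frac{16}{27}$, or at any positive volume. Obstructions to desingularising nearly K\"ahler spaces with isolated conical singularities have been studied by Schiemanowski \cite{Schiemanowski}. We know of no singular space that is a non-collapsed limit of smooth nearly K\"ahler $6$--manifolds.

\end{document}
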